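# Von Neumann–Morgenstern solutions of network bargaining games

Claude

*Autonomous unpublished manuscript*

## Abstract

We study von Neumann–Morgenstern (vNM) stable sets in markets where agents sign bilateral contracts along the edges of a network. Núñez and Rafels proved that such a set exists whenever the network is bipartite and each agent signs at most one contract. We show how far their theorem extends in the three standard models of network bargaining.

With one contract per agent, bipartiteness can be dropped for generic weights. Every network with a strictly stable outcome has a vNM set that is a finite union of polytopes and makes no payments outside contracts. If one side of a bipartite market may sign two contracts, such a description can be impossible: we give an explicit market with no semialgebraic vNM set. If both sides may sign two contracts, a vNM set need not exist, and deciding whether one exists is $\Sigma^1_1$-complete, even when every contract is worth one dollar.

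## 1 Introduction

A firm and a worker who sign a contract must agree on how to split what it earns, and each of them bargains with an eye on the other contracts he or she could sign. Network bargaining represents the possible contracts as the edges of a graph and asks which divisions can be expected.

Kleinberg and Tardos [9] studied *stable* and *balanced* outcomes as answers to this question. Bateni, Hajiaghayi, Immorlica and Mahini [2] identified these outcomes with the core and with its intersection with the prekernel. They did so when every agent signs at most one contract, and also in bipartite markets where only one side is so restricted. Their broader proposal was to treat a network as a cooperative game, and to ask which classical solutions it has and which of them can be computed.

We pursue this proposal for the solution with which cooperative game theory began [19]. An outcome may be rejected because some coalition prefers another one, yet the preferred outcome may itself be open to objection. A *von Neumann–Morgenstern stable set*, or *vNM set*, accounts for this. None of its members dominates another, and every other outcome is dominated by one of its members. Lucas [11] showed that a general game may have no vNM set. For the assignment game, the question of Shapley and Shubik [16] stayed open for forty years, until Núñez and Rafels [12] proved existence.

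**Our Results.** We first remove the bipartiteness assumption. In the Kleinberg–Tardos model, every game with a strictly stable outcome has a polyhedral vNM set. For all weights outside finitely many hyperplanes, this covers every game that has a stable outcome at all. The set is selected by a lexicographic maximization in the spirit of the nucleolus [13].

We then turn to the constrained bipartite games of [2]. Their core and nucleolus are as tractable as those of assignment games, but their vNM sets are not. In a market with 114 agents, any vNM set must change its shape within every interval of a range of prices.

Finally, we allow two contracts on both sides. These markets always have stable outcomes [18], and their core can be tested in polynomial time [4]. We show that they need not have a vNM set, and that no algorithm can tell whether they do. Capacity one is thus the exact threshold for existence in two-sided markets with a common bound on capacities. As a consequence, existence is undecidable for general games with transferable utility, a possibility raised by Deng and Papadimitriou [5].

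Two cases remain open. We do not know whether matching games without a strictly stable outcome always have a vNM set, or whether constrained bipartite games always have one.

**Related work.** The closest work is that of Núñez and Rafels [12]. Following a proposal of Shubik, they construct a vNM set among the outcomes of one optimal matching, and we search in the same region in Section 3. Shapley [14] solved the quota games, in which the worth of a pair is the sum of two individual quotas. Solymosi and Raghavan [17] characterized the assignment games whose core is a vNM set. The mechanism behind their condition, a core in which any agent's earnings can fall to zero, reappears in Lemma 4.1.

Section 5.2 builds on ideas from Lucas's example [11]: a cube of outcomes, an undominated simplex in one corner, and an odd cycle of dominations. Shapley [15] had earlier shown that a vNM set can contain an arbitrary closed component. Encoding counters by powers of two is a standard device.

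Karmokar and Mishra [8] study vNM stability in job matching, with domination defined on matchings and wages. We use the classical relation on imputations. Faenza, Stein and Wan [6] prove hardness for roommate markets without money. The survey [3] covers the complexity of other solution concepts in our games.

## 2 Preliminaries

A *bargaining game* is a simple graph $G=(N,E)$ with weights $w_{ij}>0$ and integer capacities $c_i\ge1$. A set of edges, or contracts, is *feasible* if each agent $i$ lies in at most $c_i$ of them. The *value* $\nu(S)$ is the largest weight of a feasible set of contracts inside $S$.

As in [2], a *matching game* has all capacities equal to one. A *constrained bipartite game* is bipartite and has capacity one throughout one side. We write $x(S)=\sum_{i\in S}x_i$.

### 2.1 Solution Concepts

**Definition 2.1.** An *imputation* is a vector $x\ge0$ with $x(N)=\nu(N)$. It *dominates* an imputation $y$, written $x\to y$, if some nonempty $S$ has $x(S)\le\nu(S)$ and $x_i>y_i$ for all $i\in S$. Let $\operatorname{Dom}K$ be the set of imputations dominated by members of $K$. A *vNM set* is a set $K$ of imputations whose complement is $\operatorname{Dom}K$.

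Since $\operatorname{Dom}K$ is relatively open, vNM sets are closed. We use the same terminology in any digraph, and we need two simple facts.

**Lemma 2.2.** *If $x\to y$, then there is a nonempty connected feasible set of contracts $F$ whose agents all prefer $x$ to $y$ and together receive at most $w(F)$ in $x$.*

**Proof.** Split the dominating coalition into the components of an optimal set of contracts. Some component receives at most its weight. It is not a single agent, since $x_i>y_i\ge0$. □

**Lemma 2.3.** *Let $Z\subseteq X'\subseteq X$, where no arc of the digraph $X$ enters $Z$, and $X\setminus X'\subseteq\operatorname{Dom}Z$. Then $X$ and the subgraph induced by $X'$ have the same vNM sets.*

**Proof.** Every vNM set of either digraph contains $Z$. Hence it dominates, and avoids, all of $X\setminus X'$. □

In a matching game, an *outcome* on a matching $M$ divides the weight of each edge of $M$ between its ends and pays the unmatched agents nothing.

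**Definition 2.4.** An outcome $x$ on $M$ is *stable* if $x_i+x_j\ge w_{ij}$ for every edge $ij\notin M$. It is *strictly stable* if all these inequalities are strict.

A stable outcome exists exactly when the fractional matching program has an integral optimum [2]. Outside finitely many hyperplanes of weights, that program has a unique optimum. If this optimum is integral, strict complementary slackness gives a strictly stable outcome.

### 2.2 Results

Section 3 proves the following existence theorem.

**Theorem 2.5.** *If a matching game has a strictly stable outcome on $M$, then it has a vNM set that consists of outcomes on $M$ and is a finite union of polytopes.*

The next theorem is proved in Section 4.2.

**Theorem 2.6.** *There is a constrained bipartite game with 114 agents, unit weights and capacities at most two that has no semialgebraic vNM set.*

A decision problem is in $\Sigma^1_1$ if it asks whether some set of integers satisfies an arithmetical condition. A problem complete for this class lies outside the arithmetical hierarchy, so neither it nor its complement is recursively enumerable. Section 5 proves our last theorem.

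**Theorem 2.7.** *Some bipartite games with unit weights and capacities at most two have no vNM set. Deciding whether such a game has a vNM set is $\Sigma^1_1$-complete.*

## 3 The Matching Game

Fix a strictly stable outcome $x^*$ on $M$. By linear programming duality, $M$ has maximum weight. Let $V$ be the set of matched agents, and let $\bar i$ be the partner of $i$. We describe an outcome $x$ on $M$ by its *losses* $d=x^*-x$. The outcomes then form the box
$$B=\{d\in\mathbb R^V:\ d_{\bar i}=-d_i,\ d_i\le x^*_i\ \text{ for all } i\}.$$

An *outside edge* is an edge $ij\notin M$ with both ends in $V$. Its *slack* is $\gamma_{ij}=x_i^*+x_j^*-w_{ij}>0$. Within $B$, partners cannot both gain and unmatched agents cannot gain at all. By Lemma 2.2, $d\to d'$ exactly when some outside edge satisfies
$$d_i+d_j\ge\gamma_{ij},\qquad d_i<d'_i,\qquad d_j<d'_j. \tag{1}$$

### 3.1 Clauses

A *clause* is a triple $(i,j,p)$, where $ij$ is an outside edge and $p\ge\gamma_{ij}/2$. Its *owner* is $i$ and its *radius* is $p$. It *forbids* the points with $d_i>p$ and $d_j>\gamma_{ij}-p$.

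For a set $\Sigma$ of clauses, let $K(\Sigma)$ be the closed set of points of $B$ that no clause in $\Sigma$ forbids. It contains $0$. For $r\ge 0$, let $\pi_r$ clip each coordinate to $[-r,r]$. This map sends $B$ into itself.

**Lemma 3.1.** *Let $d\in B$ and $r\ge0$.*

1. *A clause that forbids $\pi_r(d)$ has radius less than $r$ and forbids $d$.*
2. *Suppose $d_i\ge r$ and $r<t\le x^*_i$. Let $d'$ agree with $\pi_r(d)$, except that $d'_i=t$ and $d'_{\bar i}=-t$. A clause that forbids $d'$ and is not owned by $i$ has radius less than $r$ and forbids $d$. If $(i,l,p)$ forbids $d'$ and $p\le r+\gamma_{il}$, then $d_l>\gamma_{il}-p$.*
3. *Any two points $b,z\in K(\Sigma)$ are joined by a path in $K(\Sigma)$ on which each coordinate stays between its values at $b$ and $z$.*

**Proof.** We use the fact that $\pi_r(d_l)>q\ge-r$ implies $d_l>q$.

If $(k,l,p)$ forbids $\pi_r(d)$, then $p<r$. Both thresholds $p$ and $\gamma_{kl}-p$ therefore exceed $-r$, which proves part 1.

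In part 2, the owner cannot be $\bar i$, because $d'_{\bar i}<0$. If the owner is $k\notin\{i,\bar i\}$, then again $p<r$ and $d_k>p$. The other end $l$ is not $\bar i$, since $-t<\gamma_{kl}-p$. If $l=i$, then $d_i\ge r>p\ge\gamma_{kl}-p$. Otherwise the fact above applies to $l$. The same fact gives the last assertion of part 2.

For part 3, note that $K(\Sigma)$ is closed under coordinatewise medians. Indeed, if the median of three points exceeds both thresholds of a clause, then so does one of the three. By part 1, clipping gives a path $\xi$ in $K(\Sigma)$ from $b$ through $0$ to $z$. The median of $b$, $z$ and $\xi$ is the required path. □

### 3.2 A lexicographic choice

Let $\Lambda$ exceed all $x_i^*$ and all slacks. For each ordered outside edge, choose a number $\rho_{ij}\in[\gamma_{ij}/2,\Lambda]$. Let $\Sigma(\rho)$ consist of the clauses $(i,j,p)$ with $p\le\rho_{ij}$.

Call $\rho$ *admissible* if, for every $k\in V$, the set $K(\Sigma(\rho))$ contains a *witness* for $k$, that is, a point with $d_k=x_k^*$. The choice $\rho_{ij}=\gamma_{ij}/2$ is admissible: as a witness for $k$, take the point that is zero outside $\{k,\bar k\}$. The admissible vectors form a compact set, because clauses forbid by strict inequalities and limits of witnesses are therefore witnesses.

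Choose an admissible $\rho$ whose entries, sorted in nondecreasing order, are lexicographically largest. Put $K=K(\Sigma(\rho))$. The region forbidden through each edge is described by finitely many linear inequalities, so $K$ is a finite union of polytopes.

**Lemma 3.2.** *If $d\in K$ and $d_i>\rho_{ij}$, then $d_j\ge\gamma_{ij}-\rho_{ij}$.*

**Proof.** Suppose not, and put $r=\rho_{ij}$. Choose $\varepsilon>0$, smaller than every slack, such that
$$d_i>r+\varepsilon,\qquad d_j<\gamma_{ij}-r-\varepsilon,$$
and such that every entry of $\rho$ above $r$ is also above $r+\varepsilon$.

Form $\rho'$ by raising $\rho_{ij}$ to $r+\varepsilon$ and replacing each entry $\rho_{kl}>r$ by $\max\{r+\varepsilon,\gamma_{kl}/2\}$. The sorted vector increases lexicographically. The only new clauses are $(i,j,p)$ with $r<p\le r+\varepsilon$. We reach a contradiction by finding a witness for each $k$ under $\rho'$.

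If $x^*_k\le r$, clip an old witness at $r$. No new clause forbids the result.

If $x_k^*>r$, let $e$ be an old witness for $k$ when $k\ne i$, and let $e=d$ when $k=i$. Apply the construction of Lemma 3.1(2) to $e$, at agent $k$ and with $t=x_k^*$, to obtain $e'$. Suppose a clause of $\Sigma(\rho')$ forbids $e'$.

- If its owner is not $k$, then its radius is below $r$. It is then an old clause that forbids $e$, which is impossible.
- If it is $(k,l,p)$ with $p>r+\varepsilon$, then $p=\gamma_{kl}/2$. It requires $e'_l>p$, whereas $e'_l\le r$.
- If it is $(k,l,p)$ with $p\le r+\varepsilon$, then $e_k>p$, and Lemma 3.1(2) gives $e_l>\gamma_{kl}-p$. The clause forbids $e$, so it is new and $(k,l)=(i,j)$. This contradicts $d_j<\gamma_{ij}-r-\varepsilon$.

Thus $e'$ is a witness for $k$. □

**Proof of Theorem 2.5.** *No point of $K$ dominates another.* Let $d\in K$ and $d'\in B$ satisfy (1), with $d_i\ge d_j$. Then $p=\min\{d_i,\rho_{ij}\}$ is at least $\gamma_{ij}/2$. Moreover $d_j\ge\gamma_{ij}-p$, by (1) or by Lemma 3.2. Hence the clause $(i,j,p)$ forbids $d'$.

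*Every imputation outside $B$ is dominated.* Such an imputation gives some matched pair less than the weight of its edge. By admissibility and clipping, $K$ realizes every division of that weight. One of these divisions is better for both partners.

*Every $y\in B\setminus K$ is dominated.* Let $r$ be the infimum of the radii of the clauses in $\Sigma(\rho)$ that forbid $y$. Let $(i,j)$ be an ordered edge whose clauses give this infimum. Then
$$r=\max\{\gamma_{ij}/2,\ \gamma_{ij}-y_j\}<y_i.$$
If $y_j>\gamma_{ij}/2$, then $\pi_r(y)$ lies in $K$ by Lemma 3.1(1), and it dominates $y$ through $ij$.

Otherwise $y_j=\gamma_{ij}-r$ and $\rho_{ij}>r$. Choose $t\in(r,y_i)$ with $t\le\rho_{ij}$ and with $t-r$ smaller than every slack. Apply the construction of Lemma 3.1(2) to $y$, at agent $i$, and call the result $z$. By the choice of $r$, only clauses owned by $i$ can forbid $z$.

Clipping a witness gives $b\in K$ with $b_i=t$. Apply Lemma 3.1(3) to the clauses of $\Sigma(\rho)$ not owned by $i$. We obtain a path from $b$ to $z$ that respects those clauses and keeps coordinate $i$ equal to $t$. On this path, the clauses owned by $i$ amount to the inequalities
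$$d_l\le\gamma_{il}-\min\{t,\rho_{il}\}\qquad\text{for all outside edges $il$ with }\gamma_{il}/2<t.$$
They hold at $b$. The one for $j$ fails at $z$, since $z_j=\gamma_{ij}-r$.

Let $e$ be the end of the longest initial segment of the path on which they all hold. Then $e\in K$, and some inequality, say the one for $l$, is tight at $e$ and fails later on the path. Coordinate $l$ stays between $b_l$ and $z_l$, so $z_l>e_l$. As $e_l\ge\gamma_{il}-t>-r$, it follows that $y_l>e_l$. We also have $y_i>t=e_i$ and $e_i+e_l\ge\gamma_{il}$. Thus $e\to y$. □

## 4 Markets Described by Prices

All remaining games are bipartite, with a left and a right side, and have unit weights. We first give a construction in which only a few prices matter. We then apply it to the constrained game.

### 4.1 Gadgets and pools

Fix a finite set $\mathcal T$ of *types*. A *gadget* is a path of agents that alternates between the two sides. Each agent has a type and a capacity of one or two. Interior agents have capacity two, and adjacent agents have different types. We write $L^c_t$ and $R^c_t$ for a left and a right agent of type $t$ and capacity $c$.

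Given finitely many vertex-disjoint gadgets, we complete them to a game. For each type, let $g_L$ and $g_R$ be the total capacities of its left and right gadget agents. Add $g_R+2$ left and $g_L+2$ right *pool agents* of that type, each of capacity one. Join every pool agent to all agents of its type on the other side. These edges can fill every capacity, so $\nu(N)$ is the sum of $g_L+g_R+2$ over the types.

A vector $u\in[0,1]^{\mathcal T}$ gives each left agent of type $t$ the *price* $u_t$, and each right agent of type $t$ the price $1-u_t$. Paying every agent its capacity times its price is an imputation, which we identify with $u$.

The *diagonal* consists of the vectors $u$ with equal coordinates. It lies in the core, because the prices at the two ends of each edge sum to one. In particular, it is undominated.

A *subpath* is a subpath of a gadget with at least two agents. Its *excess* $\epsilon_Q(u)$ is the total payment to the subpath $Q$ minus its number of edges. The *price digraph* on $[0,1]^{\mathcal T}$ has an arc $u\to u'$ if some subpath $Q$ has $\epsilon_Q(u)\le0$ and all its agents have higher prices in $u$ than in $u'$. In that case $\epsilon_Q(u')<0$.

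**Lemma 4.1.** *The vNM sets of the game are exactly those of the price digraph.*

**Proof.** Let $y$ be an imputation not dominated by the diagonal, and put $p_i=y_i/c_i$. Fix a type. Let $a_1\le a$ be the two smallest values of $p$ in its left pool, and let $b_1\le b$ be the two smallest in its right pool.

Every left agent $i$ of the type has $p_i\ge1-b$. Otherwise a diagonal point with coordinates strictly between $p_i$ and $1-b$ would dominate $y$, through $i$ and the $c_i$ cheapest right pool agents. In the same way, every right agent of the type has $p_i\ge1-a$, and $a_1+b_1\ge1$. The type therefore receives at least
$$g_L(1-b)+g_R(1-a)+a_1+(g_R+1)a+b_1+(g_L+1)b=g_L+g_R+(a_1+b_1)+(a+b),$$
which is at least $g_L+g_R+2$.

Summing over the types shows that equality holds throughout. Hence all left agents of the type have $p_i=a$, and all right agents have $p_i=1-a$. So $y$ is a price vector, and Lemma 2.3 lets us discard all other imputations.

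Between two price vectors, a left and a right agent of the same type cannot both gain. The set $F$ in Lemma 2.2 thus contains no pool edge, and is the edge set of a subpath. Conversely, the edges of every subpath are feasible. □

### 4.2 The constrained bipartite game

**Proof of Theorem 2.6.** Take a type $o$ and a type $k$ for each $k\in\mathbb Z_5$. For each $k$, use the three gadgets
$$L^1_k\,R^1_o,\qquad R^1_k\,L^2_o\,R^1_{k+2},\qquad R^1_k\,L^2_{k+1}\,R^1_o.$$
There are 40 gadget agents and 74 pool agents, and every right agent has capacity one.

Let $K$ be a vNM set. It contains the diagonal. Through the first gadget, the diagonal dominates every $y$ with $y_k<y_o$. Through the second, it dominates every $y$ with $y_k,y_{k+2}>y_o$. Thus each $x\in K$ has $x_k\ge x_o$ for all $k$, with strict inequality only within one adjacent pair $\{j,j+1\}$.

For $s\in(1/2,1)$ and small $\varepsilon>0$, let $p_k(s,\varepsilon)$ have coordinate $k$ equal to $s+2\varepsilon$, coordinate $k+1$ equal to $s+\varepsilon$, and all other coordinates equal to $s$. Since $s>1/2$, no two-agent subpath has negative excess at this point. No $x\in K$ dominates it through a whole gadget of the second kind, since that would need $x_o>s>x_j$ for some $j$. Among whole gadgets of the third kind, only the one with index $k+1$ has negative excess. Hence $x\in K$ dominates $p_k(s,\varepsilon)$ if and only if
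$$x_o<s<x_{k+2},\qquad x_{k+1}<s+\varepsilon,\qquad 2x_{k+2}\le x_{k+1}+x_o. \tag{2}$$

Let $S_k$ be the set of $s\in(1/2,1)$ for which some $y\in K$ has $y_o=s<\min\{y_k,y_{k+1}\}$. Any $x$ satisfying (2) with $\varepsilon\le y_{k+1}-s$ also dominates such a $y$. So $s\in S_k$ exactly when $p_k(s,\varepsilon)\in K$ for all sufficiently small $\varepsilon$.

*If $S_{k+1}$ misses an open interval $I\subseteq(1/2,1)$, then $S_k$ contains $I$.* Let $s\in I$ and let $\varepsilon$ be small. A point $x\in K$ satisfying (2) has $s-\varepsilon<x_o<s$, so $x_o\in I$. It also has $x_{k+1},x_{k+2}>x_o$, so $x_o\in S_{k+1}$. This is impossible, and hence $p_k(s,\varepsilon)\in K$.

*If $S_{k+1}$ contains $I$, then $S_k$ misses a subinterval of $I$.* Since $K$ is closed, the Baire category theorem gives an open subinterval $I'$ and a number $\varepsilon_0>0$ such that $p_{k+1}(s,\varepsilon)\in K$ for all $s\in I'$ and all $\varepsilon\le\varepsilon_0$. For $s\in I'$, any $\varepsilon>0$ and sufficiently small $\eta>0$, the point $p_{k+1}(s-\eta,2\eta)$ lies in $K$ and satisfies (2). Thus $s\notin S_k$.

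Suppose some $S_k$ contains or misses an interval. Five applications of these two statements give the opposite conclusion for $S_k$ on a subinterval. Therefore each $S_k$ and its complement are both dense in $(1/2,1)$. This cannot happen if $K$ is semialgebraic. □

## 5 Deciding Existence with Capacity Two

The reduction has three steps. We show that a network can enforce linear domination rules on a cube, at the cost of one extra coordinate. We then show that such rules can express any digraph defined by strict linear inequalities. Finally, we choose a digraph that simulates a counter machine.

### 5.1 From rules to networks

A *rule* on the cube $[0,1]^J$ is a function $f(\zeta)=1+\sum_ja_j\zeta_j$ with all $|a_j|\le1$. It gives an arc $\zeta\to\zeta'$ if
$$f(\zeta)\le0\quad\text{and}\quad a_j(\zeta_j-\zeta'_j)>0\ \text{ whenever } a_j\ne0.$$
Both ends of such an arc have $f\le0$.

A finite set of rules defines the *cube digraph*. We call the set *odd* if there is $\delta=3^{-k}$ such that, in each rule, all coefficients are integer multiples of $\delta$ and $\sum_j|a_j|/\delta$ is odd.

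For *levels* $s,s'\in(0,1)$, write $\sigma=\min\{s,1-s\}$ and $\sigma'=\min\{s',1-s'\}$. For $H\ge1$, the *$H$-lift* of the cube digraph has vertex set $(0,1)\times[0,1]^J$. It has an arc $(s,\zeta)\to(s',\zeta')$ if some rule satisfies
$$f(\zeta)\le0\quad\text{and}\quad \operatorname{sgn}(a_j)(\sigma\zeta_j-\sigma'\zeta'_j)>H|s-s'|\ \text{ whenever }a_j\ne0. \tag{3}$$

Each level of the lift is a copy of the cube digraph. Moreover, every arc of the lift projects to an arc of the cube digraph. This is because $\sigma(\zeta_j-\zeta_j')$ differs from $\sigma\zeta_j-\sigma'\zeta'_j$ by at most $|s-s'|$.

**Proposition 5.1.** *From an odd set of rules one can compute an integer $H$ and a bipartite game with unit weights and capacities at most two, such that the game has a vNM set if and only if the $H$-lift has one.*

Put $m=4|J|$. Let $H$ be a power of three with $H\delta\ge2(m+1)$ and $H>4m^2|J|$. We use a type $o$ and two types $j,j'$ for each $j\in J$. The *mirror image* of a gadget is obtained by exchanging $L$ with $R$ and each $j$ with $j'$.

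For each $j$, we take three *tie gadgets* and their mirror images:
$$L^1_j\,R^1_o,\qquad L^1_j\,R^2_o\,L^1_{j'},\qquad L^2_o\,(R^2_j\,L^2_o)^H.$$

For each rule, we take the following *rule gadget* and its mirror image. It has $n_j=H|a_j|$ agents for coordinate $j$, all of capacity two. Their total number is odd, so both ends of the path are on the same side.

If $a_j>0$, an agent for $j$ has type $j$ when it is on the left and type $j'$ when it is on the right. If $a_j<0$, the two types are exchanged.

The path consists of $2m+1$ consecutive blocks, alternately *negative* and *positive*, beginning and ending with a negative one. When $a_j<0$, the agents for $j$ are spread as evenly as possible over the $m+1$ negative blocks. When $a_j>0$, they are spread in the same way over the $m$ positive blocks. Within a block, the agents for one coordinate are consecutive. There are at least two of them, so both sides are represented.

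Let $X$ be the set of price vectors of the form
$$u_o=s,\qquad u_j=s+z_j,\qquad u_{j'}=s-z_j,\qquad z_j=\sigma\zeta_j/H,$$
with $s\in[0,1]$, $\sigma=\min\{s,1-s\}$ and $\zeta\in[0,1]^J$. Let $X_0\subseteq X$ consist of those with at most one nonzero $z_j$.

On $X$, the price of an agent is its base price, $s$ or $1-s$, plus a deviation of $0$ or $\pm z_j$. In a rule gadget, an agent for $j$ has deviation $\operatorname{sgn}(a_j)z_j$. If all agents of a subpath $Q$ have capacity two, then
$$\epsilon_Q=\beta_Q+2\cdot(\text{sum of the deviations in }Q). \tag{4}$$
Here $\beta_Q$ is $2s$ if both ends of $Q$ are on the left, $2(1-s)$ if both are on the right, and $1$ otherwise. In all cases $\beta_Q\ge2\sigma$.

**Lemma 5.2.** *Subpaths of tie gadgets have nonnegative excess on $X$. No arc of the price digraph enters $X_0$, and $X_0$ dominates every price vector outside $X$.*

**Proof.** The construction is symmetric under mirroring, which replaces $s$ by $1-s$ and preserves $z$.

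On $X$, the first tie gadget has excess $z_j$. The second has excess $0$, and its proper subpaths have excess $1-s\pm z_j\ge0$. By (4), every subpath of the third has excess at least $2\sigma-2Hz_j\ge0$.

On $X_0$, the deviations in a subpath of a rule gadget sum to at least $-\sigma$, because $n_j\le H$. So all subpaths have nonnegative excess on $X_0$, and no arc enters it.

Now let $y$ be a price vector not dominated by $X_0$. Put $s=y_o$, $\alpha=y_j-s$ and $\alpha'=s-y_{j'}$.

- If $\alpha<0$, a diagonal point dominates $y$ through the first tie gadget. Hence $\alpha\ge0$, and by symmetry $\alpha'\ge0$.
- If $\alpha>\sigma/H$, take the point of $X_0$ with $\zeta_j=1$ at a level slightly above $s$. At that point, either the third tie gadget or that gadget without its two ends has excess zero, and all its agents gain. Hence $\alpha\le\sigma/H$, and by symmetry $\alpha'\le\sigma/H$.
- If $\alpha<\alpha'$, take the point of $X_0$ with $z_j=(\alpha+\alpha')/2$ at a level slightly below $s$. It dominates $y$ through the second tie gadget. The mirror image excludes $\alpha>\alpha'$.

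Thus $0\le\alpha=\alpha'\le\sigma/H$ for every $j$, and $y\in X$. □

The next lemma says that a part of a rule gadget can do nothing that the whole gadget or its mirror image cannot.

**Lemma 5.3.** *Let $u\in X$ have $0<s<1$, and let $Q$ be a subpath of a gadget for the rule $f$. If $\epsilon_Q(u)\le0$, then $f(\zeta)\le0$, and $Q$ contains a left and a right agent for every $j$ with $a_j\ne0$.*

**Proof.** Give each agent for $j$ the weight $\operatorname{sgn}(a_j)\zeta_j$. By (4), $Q$ has weight at most $-H$. Put
$$n^+=\sum_{a_j>0}n_j\zeta_j,\qquad n^-=\sum_{a_j<0}n_j\zeta_j.$$
Then $f(\zeta)=1+(n^+-n^-)/H$ and $n^-/(m+1)<H/4$. Each negative block has weight at least $-n^-/(m+1)-|J|$. Each positive block has weight at least $n^+/m-|J|$.

Two negative blocks together weigh more than $-H$, so $Q$ meets at least three of them. It therefore contains a whole block of each sign, which proves the second assertion.

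Suppose $f(\zeta)>0$, that is, $n^+-n^->-H$. Say that $Q$ meets $k+1$ negative blocks, so that it contains the $k$ positive blocks between them. If $k=m$, its weight is at least $n^+-n^->-H$. If $k<m$, its weight is at least
$$\frac km(n^+-n^-)-\Big(1-\frac km\Big)\frac{n^-}{m+1}-(2k+1)|J|\ \ge\ -H+\frac{3H}{4m}-2m|J|\ >\ -H.$$
Both cases are contradictions. □

**Proof of Proposition 5.1.** By Lemmas 4.1, 5.2 and 2.3, we may restrict the price digraph to $X$. There only rule gadgets produce arcs. The two points with $s\in\{0,1\}$ are isolated, since they lie in $X_0$ and give one whole side the price zero.

Consider two other points of $X$. A left and a right agent for $j$ both gain exactly when
$$\operatorname{sgn}(a_j)(z_j-z'_j)>|s-s'|,$$
which is the inequality in (3). By Lemma 5.3, every arc therefore satisfies (3). Conversely, by (4), one of the two whole gadgets for $f$ has excess $2\sigma f(\zeta)$, so (3) gives an arc. Thus $X$ is the lift together with two isolated vertices. □

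### 5.2 From polyhedral digraphs to rules

A *polyhedral digraph* $\mathcal D$ has a finite set $A$ of *sorts*. Its vertices are the pairs $(a,p)$ with $a\in A$ and $p\in[0,1]^{d_a}$. Its arcs are given by finitely many *links*. A link $e$ from a sort $a$ to a different sort $b$ gives the arcs
$$(a,p)\to(b,p')\quad\text{whenever}\quad F_e(p)>G_e(p').$$
Here $F_e$ and $G_e$ are rational affine maps into $[0,1]^{k_e}$, compared coordinatewise. After rescaling, any finite list of strict rational linear inequalities in $(p,p')$ has this form. The list may be empty.

We now build a cube digraph that contains $\mathcal D$. Its coordinates are:

- a *label* for each element of $A\cup\{*\}$;
- a triple of coordinates $W_0$;
- a set $D$ consisting of $\max_a d_a$ coordinates and, for each link $e$, a triple $W_e$ and a set $C_e$ of $k_e$ coordinates.

Define an injective affine map $\varphi_a:[0,1]^{d_a}\to[0,1]^D$ as follows. It copies $p$ into the first coordinates. For each link $e$ leaving $a$, it is $5/6$ on $W_e$ and $F_e(p)$ on $C_e$. For each link $e$ entering $a$, it is $1$ on $W_e$ and $G_e(p)$ on $C_e$. It is zero elsewhere.

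For $v=(a,p)$ and $\lambda\in(0,1]$, let $[v,\lambda]$ be the point with label $a$ equal to $\lambda$, all other labels zero, all ones on $W_0$, and $\varphi_a(p)$ on $D$.

Say that a point $y$ of a cube is *movable* for an affine function if $y_j<1$ for each positive coefficient and $y_j>0$ for each negative coefficient. For each sort $b$, we need a finite list $\mathcal L_b$ of integer affine functions with two properties. They are nonnegative on the image of $\varphi_b$. Also, every other $y\in[0,1]^D$ is movable for some $\ell\in\mathcal L_b$ with $\ell(y)<0$.

To obtain the list, start from any inequality description of the image. Close it under substituting $1$ for a variable with positive coefficient, and $0$ for a variable with negative coefficient. These substitutions can only increase a function on the cube. They leave its value at $y$ unchanged when $y$ already has the substituted value. Hence both properties hold.

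Fix $w_0\in W_0$, and let $\hat\ell$ be $\ell$ with its constant term multiplied by $\zeta_{w_0}$. The rules are:

- **(S)** $1-\zeta_a-\zeta_b-\zeta(W)$, for distinct labels $a,b$ and each triple $W$;
- **(P)** $1-\frac{13}{27}\zeta(W_e)+\delta\zeta_w+\delta\zeta_*-\delta'\zeta_b$, for each link $e$, each $w\in W_0$ and each $b\in A$;
- **(C)** $1-\frac13\zeta(W_0)+\delta\hat\ell(\zeta)+\delta\zeta_*-\delta'\zeta_b$, for each $b\in A$ and each $\ell\in\mathcal L_b$;
- **(L)** $1-\frac49\zeta(W_e)+\delta\zeta(C_e)+\delta\zeta_a-\delta'\zeta_b$, for each link $e$ from $a$ to $b$.

Here $\delta=3^{-k}$ is so small that, in each rule, the absolute values of the terms involving $\delta$ and $\delta'$ total at most $1/100$ on the cube. We choose $\delta'\in\{\delta,2\delta\}$ separately for each rule, so that the set of rules is odd.

The rules (S) keep the sorts apart. The rules (P) and (C) remove points that do not encode vertices, and the rules (L) supply the arcs. Let $Z$ be the union of the simplex $\sum_j\zeta_j\le1$ and the face on which all labels in $A$ vanish. Let $\Omega$ be the complement of $\operatorname{Dom}Z$.

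**Lemma 5.4.** *No arc of the cube digraph enters $Z$. All points $[v,\lambda]$ lie in $\Omega$. The arcs within $\Omega$ are exactly the arcs $[v,\lambda]\to[v',\lambda']$ with $v\to v'$ in $\mathcal D$.*

**Proof.** Every rule is nonnegative on the simplex and has a negative coefficient at some label in $A$. So no arc enters $Z$.

Call a point *far* if its sum on some triple exceeds $2$. Both ends of an arc given by (P), (C) or (L) are far. For (L), both ends have $\zeta(W_e)\ge2.2$.

Suppose that $y$ is positive on $T=\{a,b\}\cup W$, where $a,b$ are distinct labels and $W$ is a triple, and that $y(T)>1$. Restricting $y$ to $T$ and dividing by $y(T)$ gives a point of the simplex that dominates $y$ by (S). This has two consequences. No (S)-arc ends in $\Omega$, and a far point of $\Omega$ has at most one positive label.

The tail of a (P)- or (C)-arc is far and has $\zeta_*>0$. If it lies in $\Omega$, it therefore lies in $Z$, and the head is outside $\Omega$. So only (L)-arcs remain within $\Omega$.

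Let $y$ be either end of such an arc. It has exactly one positive label $b$, which lies in $A$, and $y(W_e)\ge2.2$ for some link $e$. Consider a (P)- or (C)-rule for $b$, and let $h$ be that rule without its label terms. We claim that $y$ cannot both satisfy $h(y)<0$ and be movable for $h$. Otherwise, move each coordinate of $y$ slightly in the direction of its coefficient in $h$, set label $b$ to zero, and give label $*$ a tiny positive value. The result lies in $Z$ and dominates $y$.

Applied to (P), the claim shows that $y$ equals one on $W_0$. For the rules (C) we then have $h(y)=\delta\ell(y_D)$. The claim now shows that $y_D$ lies in the image of $\varphi_b$. Thus $y$ has the form $[v,\lambda]$.

Next, let $y=[v,\lambda]$ have sort $b$, and suppose some $z\in Z$ dominates it. The rule is not (S), since $y$ has only one positive label. It is not (P), since $y$ equals one on $W_0$. So $z$ is far, and all its labels in $A$ vanish, which excludes (L). The rule is therefore a (C)-rule for $b$. But its value at $z$ exceeds $h(y)=\delta\ell(y_D)\ge0$, a contradiction. Hence $y\in\Omega$.

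Finally, consider the (L)-rule of a link $e$ from $a$ to $b$. Its tail must have label $a$ positive, and its head must have label $b$ positive. Take points $[(a,p),\lambda]$ and $[(b,p'),\lambda']$. At the first, the rule has value at most $1-10/9+1/100<0$. The comparisons on $W_e$ and on the labels hold automatically. Those on $C_e$ say that $F_e(p)>G_e(p')$. □

### 5.3 The digraph of a counter machine

A *two-counter machine* has finitely many states, an initial state $q_0$, and finitely many transitions between states. Each transition acts on one counter. It increments the counter, decrements it provided it is positive, or checks that it is zero. Several transitions may be enabled at once.

The machine *recurs* if it has an infinite run that starts in $q_0$ with both counters zero and visits $q_0$ infinitely often. We use the known theorem that deciding recurrence is $\Sigma^1_1$-hard [1, 7].

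We represent the counter value $c$ by the interval $I_c=(2^{-c-1},2^{-c})$, and add a third coordinate as a clock. For a transition $\tau$ and points $p,p'\in(0,1)^3$, write $p\Rightarrow_\tau p'$ if the following hold.

- For $i=1,2$, we have $p'_i=p_i/2$ if $\tau$ increments counter $i$, $p'_i=2p_i$ if it decrements counter $i$, and $p_i'=p_i$ otherwise.
- If $\tau$ checks that counter $i$ is zero, then $p_i>1/2$.
- We have $p'_3=2p_3$, unless $\tau$ enters $q_0$, in which case $p'_3$ is unrestricted.

A *cell* is a box $I_{c_1}\times I_{c_2}\times(2^{-t},1)$ with $t\ge1$. If $p$ lies in a cell and $p\Rightarrow_\tau p'$, then $\tau$ is enabled at $(c_1,c_2)$. Moreover, $p'$ lies in a cell for the resulting counter values, with parameter $t-1$ unless $\tau$ enters $q_0$.

The digraph $\mathcal D$ has a sort $P_q$ of points $p\in[0,1]^3$ and a sort $B_q$ of boxes $(l,h)\in[0,1]^6$ for each state $q$. It also has three single-vertex sorts $T_0,T_1,T_2$. Call $(P_{q_0},p)$ *initial* if $p\in I_0\times I_0\times(0,1)$. The arcs are:

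1. $(B_q,(l,h))\to(P_q,p)$ if $l<p<h$.
2. $(P_{q'},p')\to(B_q,(l,h))$ if $p\Rightarrow_\tau p'$ for some transition $\tau$ from $q$ to $q'$ and some $p$ with $l<p<h$.
3. $v\to T_0$ for every initial vertex $v$.
4. $T_0\to T_1\to T_2\to T_0$.

For a fixed $\tau$, eliminating $p$ turns condition 2 into finitely many strict linear inequalities. So $\mathcal D$ is polyhedral.

Apply Section 5.2 to $\mathcal D$, and apply Proposition 5.1 to the resulting rules. Arcs of the lift project to arcs, and each level is a copy of the cube digraph. By Lemmas 5.4 and 2.3, we may therefore restrict the lift to $(0,1)\times\Omega$. Call the restricted digraph $\widehat{\mathcal D}$. The game has a vNM set if and only if $\widehat{\mathcal D}$ has one.

**Lemma 5.5.** *If the machine recurs, then $\widehat{\mathcal D}$ has a vNM set.*

**Proof.** Let $\mathcal P$ and $\mathcal B$ be the sets of point vertices and box vertices of $\mathcal D$. The map
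$$\Phi(S)=\mathcal P\setminus\operatorname{Dom}(\mathcal B\setminus\operatorname{Dom}S)$$
is monotone on subsets of $\mathcal P$.

A recurring run gives an infinite sequence of steps $\Rightarrow$ from an initial vertex. At each visit to $q_0$, we set the clock low enough to last until the next visit. Let $S_0$ be the set of vertices in this sequence. Every box that dominates one of them is dominated by its successor, so $S_0\subseteq\Phi(S_0)$.

By the Knaster–Tarski theorem, $\Phi$ has a fixed point $S\supseteq S_0$. Since $S$ dominates $T_0$, the set
$$K=S\cup(\mathcal B\setminus\operatorname{Dom}S)\cup\{T_1\}$$
is a vNM set of $\mathcal D$.

Now take all vertices of $\widehat{\mathcal D}$ except the vertices $(s,[v,\lambda])$ with $v\notin K$. By Lemma 5.4 and projection, no arc joins two of them. Each omitted vertex is dominated by one of them at its own level. □

**Lemma 5.6.** *If $\widehat{\mathcal D}$ has a vNM set $K$, then the machine recurs.*

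**Proof.** Say that a vertex $v$ of $\mathcal D$ is *met* if $(s,[v,\lambda])\in K$ for some $s$ and $\lambda$.

Suppose $(P_q,p)$ is met at level $s$, and $p$ lies in a cell. Regard the cell as a vertex of sort $B_q$. Its copies at level $s$ dominate a member of $K$. They are therefore outside $K$, and so are dominated by $K$. Hence some $(P_{q'},p')$ is met, where $p'$ is a successor of a point of the cell. This $p'$ again lies in a cell.

If an initial vertex is met, repeating this argument produces an infinite run of the machine. The parameter $t$ decreases at every step that does not enter $q_0$, so the run visits $q_0$ infinitely often.

It remains to rule out that no initial vertex is met. In that case, the copies of $T_0,T_1,T_2$ can be dominated by $K$ only along the triangle. For $y=(s,\lambda)$, write $(y,i)$ for the vertex $(s,[T_i,\lambda])$, with $i\in\mathbb Z_3$. By (3), there is an arc $(y,i)\to(y',i+1)$ exactly when
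$$H|s-s'|<\min\{\sigma\lambda,\ \sigma'\lambda',\ \sigma'-\tfrac56\sigma\}.$$
Denote this relation by $y\,\mathsf R\,y'$. It is reflexive and does not depend on $i$.

Suppose $\lambda\le1/12$ and $H|s-s'|<\sigma\lambda$. Then both $\sigma'-\frac56\sigma$ and $\sigma-\frac56\sigma'$ are at least $\sigma/6-|s-s'|$, which exceeds $H|s-s'|$. So when $\lambda\le1/12$, we have $y\,\mathsf R\,y'$ if and only if $y'\,\mathsf R\,y$, for every $y'$.

Suppose $(y,i)\in K$. Lowering $\lambda$ only removes incoming triangle arcs, so we may assume $\lambda\le1/12$. No vertex $(y',i+1)$ with $y\,\mathsf R\,y'$ lies in $K$. By the symmetry just proved, these are all the triangle vertices that dominate $(y,i+2)$. Hence $(y,i+2)\in K$. But $(y,i+2)$ dominates $(y,i)$, a contradiction.

Thus $K$ contains no copy of a triangle vertex. These copies are then neither in $K$ nor dominated by $K$, which is impossible. □

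### 5.4 Completing the proof

**Proof of Theorem 2.7.** Every step of the construction is computable. By Lemmas 5.5 and 5.6, the game has a vNM set exactly when the machine recurs. This proves $\Sigma^1_1$-hardness. Any machine that does not recur gives a game without a vNM set.

For membership in $\Sigma^1_1$, consider sets $\Theta$ of pairs $(S,r)$, where $S$ is a nonempty coalition and $r\in\mathbb Q^S$. Let $K_\Theta$ be the set of imputations $y$ for which no $(S,r)\in\Theta$ has $y_i<r_i$ for all $i\in S$. We claim that a vNM set exists if and only if some $\Theta$ satisfies, for all pairs $(S,r)$,
$$(S,r)\in\Theta\iff\text{some }x\in K_\Theta\text{ has }x(S)\le\nu(S)\text{ and }x_i\ge r_i\text{ for all }i\in S. \tag{5}$$
If (5) holds, then $\operatorname{Dom}K_\Theta$ is the complement of $K_\Theta$, since the rationals are dense. Conversely, given a vNM set $K$, define $\Theta$ by the right side of (5) with $K$ in place of $K_\Theta$. Then $K_\Theta=K$, and (5) holds.

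By compactness, the right side of (5) holds exactly when it holds with $\Theta$ replaced by each of its finite subsets. For a finite subset, it is a decidable statement about rational linear inequalities. So (5) is an arithmetical condition on $\Theta$. □
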